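# Every ergodic system of positive finite entropy is isomorphic to a g-measure and to a Gibbs measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every ergodic transformation with $0<h<\log k$ has a $k$-letter generator whose law is the unique $g$-measure of a continuous, strictly positive $g$-function. For ergodic transformations this answers Kalikow's questions on finite-alphabet uniform martingales, with the optimal alphabet. We also realize every such transformation as the natural extension of a Lebesgue-preserving $C^1$ expanding circle map. The same method realizes every ergodic $\mathbb Z^d$-action with $0<h<\log k$ as the unique invariant Gibbs measure of a continuous positive specification on $k$ letters.

## 1. Introduction

Let $A=\{0,\dots,k-1\}$. We treat two settings.

* **(I)** $d=1$ and $\Pi=\{-1,-2,\dots\}$.
* **(II)** $d\ge1$ and $\Pi=\mathbb Z^d\setminus\{0\}$.

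A *kernel* is a continuous map $x\mapsto g(\cdot\mid x)$ from $A^\Pi$ to the strictly positive probability vectors on $A$. A shift-invariant probability measure $\mu$ on $A^{\mathbb Z^d}$ is *consistent* with $g$ if
$$\mu(x_0=a\mid x_\Pi)=g(a\mid x_\Pi)\quad\text{a.s.}$$
In setting (I) these are the $g$-measures, or Doeblin measures. They are *uniform martingales*: the law of the present given the last $n$ letters converges uniformly to its law given the whole past. In setting (II) they are the invariant Gibbs measures of continuous positive specifications. See [2] for their description by interactions.

### Previous results

If the variations of $\log g$ are square summable, the $g$-measure is unique and Bernoulli [9]. For merely continuous $g$, several kinds of non-Bernoulli examples are known.

* Kalikow [10] constructed a uniform martingale that is K but not Bernoulli.
* Bramson and Kalikow [4] constructed a positive $g$ with several $g$-measures.
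* Berger, Conache, Johansson and Öberg [3] constructed a unique $g$-measure that is not weakly mixing.
* Quas [14, 15] constructed Lebesgue-preserving $C^1$ expanding maps that are non-ergodic, or ergodic but not weakly mixing.

Non-Bernoulli examples are also known among Markov random fields [7].

There are two general theorems. Kalikow, Katznelson and Weiss [12] showed that every zero-entropy system is a *factor* of a finite-alphabet uniform martingale. Kalikow [11] showed that every aperiodic system is a factor of a uniform martingale on a *countably infinite* alphabet. Combined with Austin's weak Pinsker theorem [1], his result gives an isomorphism for ergodic systems of positive entropy. The infinite alphabet is essential to that construction, since one letter encodes an arbitrarily long piece of an orbit.

Kalikow [11] asked the following.

* Is every finite-alphabet process a factor of a finite-alphabet uniform martingale? (Question 1, repeated in [6].)
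* If it has positive entropy, is it isomorphic to one? (Question 2.)
* Is a three-letter uniform martingale of entropy below $\log 2$ isomorphic to a two-letter one? (Question 4.)

### New results

**Theorem 1.** *In either setting, let $X$ be an ergodic measure-preserving $\mathbb Z^d$-action on a Lebesgue space with $0<h(X)<\log k$. There is a kernel $g$ that has exactly one consistent invariant measure $\mu$, and $X$ is isomorphic to the shift on $(A^{\mathbb Z^d},\mu)$.*

*Moreover, given any positive probability vector $p$ on $A$ with $H(p)=h(X)$, the kernel can be chosen uniformly as close to the constant $p$ as we wish.*

The entropy bounds are sharp. A consistent measure has positive entropy, and the only invariant measure of entropy $\log k$ is the uniform Bernoulli measure.

In particular, every ergodic zero-entropy transformation is the Pinsker factor of a unique $g$-measure on two letters, and every K-automorphism of finite entropy is isomorphic to a unique $g$-measure.

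**Corollary 2.** *Let $T$ be an ergodic transformation with $h(T)<\log k$. Then $T$ is a factor of a uniform martingale on $k$ letters. It is isomorphic to one if and only if $h(T)>0$ or $T$ is periodic.*

*Proof.* For the first claim, apply Theorem 1 to the product of $T$ with a Bernoulli shift of small entropy. An ergodic periodic transformation is isomorphic to a binary finite-step Markov chain. Conversely, in a zero-entropy process the past determines the present. In a uniform martingale a bounded part of the past then does so, and the process is periodic. ∎

This answers Questions 1, 2 and 4 affirmatively in the ergodic case. We do not treat non-ergodic systems.

**Theorem 3.** *Every ergodic transformation with $0<h<\log k$ is isomorphic to the natural extension of a $C^1$ expanding circle map of degree $k$ preserving Lebesgue measure.*

### Method

A *tube* is the set of processes whose conditional probabilities are uniformly close to a given kernel. We alternate two operations on joinings of $X$ with processes in a tube. The first makes the joining nearly an isomorphism without leaving the tube (§4). The second makes the tube much narrower (§5).

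In setting (I), narrowing is the main difficulty. By the weak Pinsker theorem, a process has essentially independent long blocks once a short message is given for each block. We build a finite-memory kernel that reads a message and then produces the corresponding block. The messages are transmitted by a very small bias in the conditional probabilities.

Approximating isomorphisms by joinings follows Burton and Rothstein (see [5]). Lemmas 7 and 9 are versions of standard steps in the theory of Ornstein and Thouvenot. Storing information in weak biases goes back to [4], and Lemma 5(b) is in the spirit of Israel's convexity arguments [8].

## 2. Joinings and tubes

Processes are stationary, finite-valued and indexed by $\mathbb Z^d$, unless stated otherwise. Spaces of laws carry the weak topology, with fixed compatible metrics. The letter $\Lambda$ denotes a cube. *Local* means depending on finitely many coordinates. We call $y_0$ *$\beta$-decodable* from $x$ if $\mathbb P(y_0\ne\Psi(x))<\beta$ for some local $\Psi$.

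We use the ergodic decomposition, the ergodic and Shannon–McMillan theorems, and Rokhlin's lemma. We also use these standard facts.

* Entropy is the average of the entropies of the ergodic components.
* The rate $h(z\mid y)=\inf_\Lambda H(z_\Lambda\mid y_\Lambda)/|\Lambda|$ is upper semicontinuous in the joint law, and $H(z_\Lambda\mid y)\ge|\Lambda|h(z\mid y)$.
* Entropy is uniformly continuous for $\bar d$, the minimum of $\mathbb P(x_0\ne z_0)$ over joinings.
* Joinings can be glued along a common marginal. If they are ergodic, the result can be taken ergodic.

An ergodic $\mathbb Z^d$-action of positive entropy is free. If its entropy is also finite, it has a finite generator [16]. The one deep input is the following.

**Weak Pinsker theorem (Austin [1]).** *For every $\kappa>0$, an ergodic $\mathbb Z^d$-action of positive finite entropy is isomorphic to a pair of independent processes $(b,y)$, where $b$ is i.i.d. and $h(y)<\kappa$.*

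We call this a *splitting*. To get a finite generator for the second factor, move a small Bernoulli factor into it if its entropy is zero.

Fix $X$ as in Theorem 1, put $h=h(X)$, and represent $X$ by a process $q$. Let $\mathcal J$ be the compact convex set of laws of stationary pairs $(q,x)$ with $x$ taking values in $A$. For $\lambda\in\mathcal J$, let $\lambda_x$ be the law of $x$, and write $h(\lambda)=h(\lambda_x)$.

Because the law of $q$ is fixed, the topology of $\mathcal J$ does not depend on the generator. For the same reason, $\lambda(x_0\ne\Phi(q))$ is continuous in $\lambda$ for every measurable $\Phi$.

On positive probability vectors we use Hilbert's metric
$$\Delta(p,p')=\max_{a,a'}\log\frac{p_a\,p'_{a'}}{p_{a'}\,p'_a}.$$
It is complete and gives the usual topology. Its closed balls are compact and convex. A vector with a zero entry is at infinite distance from every positive vector. For kernels, $\Delta$ denotes the supremum over $x$. Put
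$$r_g(x\mid y)=\operatorname{ess\,sup}\ \Delta\big(\mathbb P(x_0\in\cdot\mid x_\Pi,y),\ g(\cdot\mid x_\Pi)\big).$$
When $y$ is trivial and $x$ has law $\mu$, we write $r_g(x)$ or $r_g(\mu)$. By convexity, $r_g(x)\le r_g(x\mid y)$.

The inequality $r_g(x\mid y)\le\varepsilon$ is equivalent to
$$\mathbb E\Big[f(x_\Pi,y)\big(1_{x_0=a}\,g(a'\mid x)-e^\varepsilon 1_{x_0=a'}\,g(a\mid x)\big)\Big]\le0\tag{1}$$
for all $a,a'$ and all local $f\ge0$. It is therefore preserved by mixtures and weak limits. The inequality $r_g(x)\le\varepsilon$ also passes to almost every ergodic component, because invariant events of $x$ are $x_\Pi$-measurable modulo null sets.

Define the *tube*
$$T(g,\varepsilon)=\{\mu:r_g(\mu)<\varepsilon\}.$$
It is convex, and the conditional probabilities of its members are bounded below by a positive constant.

**Averaging.** Suppose that, for arbitrarily large $\Lambda$, a process containing $y$ is coupled with a random word $x_\Lambda$. Move the origin to a uniformly random site of $\Lambda$ and take a weak limit. This gives a stationary joining with a process $x$. Bounds on expected frequencies of local events pass to the limit.

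So does (1). Suppose $g$ is local and that, away from the boundary, the law of $x_t$ given $x_{(t+\Pi)\cap\Lambda}$ and $y_\Lambda$ is within $\varepsilon$ of $g$. Then $r_g(x\mid y)\le\varepsilon$ in the limit.

In §§3–5 the kernel $g$ is local.

## 3. Repairing a process

A process that is close to a member of a tube, in law and in entropy, can be moved into the tube by changing few letters.

**Lemma 4.** *Let $\nu\in T(g,\varepsilon)$ and $\alpha>0$. There are $\delta>0$ and a neighbourhood $V$ of $\nu$ with the following property. If $z$ has law in $V$ and $h(z\mid y)>h(\nu)-\delta$, then $(z,y)$ can be joined with a process $x$ such that*
$$\mathbb P(x_0\ne z_0)<\alpha,\qquad r_g(x\mid y)<\varepsilon.$$

Fix $\varepsilon_0$ with $r_g(\nu)<\varepsilon_0<\varepsilon$.

### Proof in setting (I)

Let $g$ have memory $M\ge1$ and entries at least $c>0$. Take a law $\rho$ on $A^N$, a word $z\sim\rho$, and an initial word $x_{1-M}\dots x_0$. Call a time $t\in[1,N]$ *bad* if $t\le M$ or
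$$\Delta\big(\rho(\cdot\mid z_1\dots z_{t-1}),\ g(\cdot\mid z_{t-M}\dots z_{t-1})\big)>\varepsilon_0.$$

Define the *repaired word* $x_1\dots x_N$ successively. If $t$ is not bad and $x,z$ agree at the preceding $M$ times, put $x_t=z_t$. Otherwise draw $x_t$ from $g(\cdot\mid x_{t-M}\dots x_{t-1})$ with fresh randomness.

Given the pasts of both words, the law of $x_t$ is within $\varepsilon_0$ of $g(\cdot\mid x_{t-M}\dots x_{t-1})$. By convexity the same is true given only the past of $x$.

Given $z$ and the past of $x$, each step is an agreement with probability at least $c$. After a bad time, the expected wait for $M$ consecutive agreements is therefore at most $Mc^{-M}$. There are then no errors until the next bad time. So, for every initial word,
$$\mathbb E\big[\#\{t:x_t\ne z_t\}\mid z\big]\le Mc^{-M}\,\#\{\text{bad times}\}.\tag{2}$$

Given $\delta$, choose $M'\ge M$ so that the $M'$-step conditional probabilities $p'$ of $\nu$ satisfy $-\int\log p'\,d\nu<h(\nu)+\delta$. Let $V$ be the set of laws satisfying this inequality. Note that $\Delta(p',g)\le r_g(\nu)$.

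Let $(z,y)$ be as in the lemma. Let $\rho$ be the conditional law of $z_{[1,N]}$ given any sub-$\sigma$-algebra of $\sigma(y)$. The chain rule gives
$$\sum_{t=M'+1}^N\mathbb E\,\mathrm{KL}\big(\rho(\cdot\mid z_{<t})\,\big\|\,p'(\cdot\mid z_{<t})\big)\le2\delta N+M'\log k.$$
At a bad time $t>M'$ the two vectors are at distance at least $\varepsilon_0-r_g(\nu)$. By Pinsker's inequality, their divergence is then at least a positive constant independent of $\delta$ and $M'$. Thus, if $\delta$ is small enough,
$$Mc^{-M}\,\mathbb E\,\#\{\text{bad times}\}\le\alpha N/2\quad\text{for all large }N.\tag{3}$$
Condition on $y_{[1,N]}$, repair, and average. ∎

### Proof in setting (II)

For a local function $\varphi$, let $S_\Lambda\varphi$ be the sum of the translates of $\varphi$ whose windows lie in $\Lambda$. Let $m_\Lambda$ be the law on $A^\Lambda$ proportional to $\exp S_\Lambda\varphi$. Away from the boundary, its single-site conditional laws are given by a local kernel $g_\varphi$. The variational principle [8] states that
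$$\mathsf P(\varphi):=\lim_\Lambda\frac1{|\Lambda|}\log\sum_{A^\Lambda}\exp S_\Lambda\varphi=\max_\mu\Big(h(\mu)+\int\varphi\,d\mu\Big).$$
Put
$$\mathrm{def}_\varphi(\mu)=\mathsf P(\varphi)-h(\mu)-\int\varphi\,d\mu=\lim_\Lambda\frac{\mathrm{KL}(\mu_\Lambda\|m_\Lambda)}{|\Lambda|}.$$
This function of $\mu$ is nonnegative and affine.

**Lemma 5.** *(a) If $r_g(\nu)<\varepsilon_0$ and $\delta>0$, there is a local $\varphi$ with $\Delta(g_\varphi,g)<\varepsilon_0$ and $\mathrm{def}_\varphi(\nu)<\delta$.*

*(b) For local $\varphi$ and $\tau>0$, any $(z,y)$ can be joined with a process $x$ such that $r_{g_\varphi}(x\mid y)\le\tau$ and*
$$\tau\,\mathbb P(x_0\ne z_0)\le\mathsf P(\varphi)-\mathbb E\varphi(z)-h(z\mid y).$$

*Proof.* (a) Take $\varphi(x)=|\Lambda|^{-1}\log\nu(x_\Lambda)$ with $\Lambda$ large. For every $\mu$,
$$h(\mu)+\int\varphi\,d\mu\le-|\Lambda|^{-1}\mathrm{KL}(\mu_\Lambda\|\nu_\Lambda)\le0.$$
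Hence $\mathrm{def}_\varphi(\nu)\le H(\nu_\Lambda)/|\Lambda|-h(\nu)$, which tends to $0$.

The quantity $\log\frac{g_\varphi(a\mid x)}{g_\varphi(a'\mid x)}$ is the average of $\log\frac{\nu(a\mid x_{\Lambda'\setminus0})}{\nu(a'\mid x_{\Lambda'\setminus0})}$ over the translates $\Lambda'\ni0$ of $\Lambda$. These terms are uniformly bounded. Whenever $\Lambda'$ contains the window of $g$, the term is within $r_g(\nu)$ of $\log\frac{g(a\mid x)}{g(a'\mid x)}$. This covers all but a vanishing fraction of the translates.

(b) Let $\rho$ be the law of $z_\Lambda$ given a value of $y_\Lambda$. Among functions that are $\tau$-Lipschitz for the unnormalized Hamming distance, choose $F$ maximizing
$$J(F)=\int F\,d\rho-\log\int e^F\,dm_\Lambda.$$
Let $\rho'$ be the law proportional to $e^Fm_\Lambda$. Its single-site conditional laws are within $\tau$ of those of $m_\Lambda$.

Optimality gives $\int(F'-F)\,d(\rho-\rho')\le0$ for every $\tau$-Lipschitz $F'$. By Kantorovich duality, $\int F\,d(\rho-\rho')=\tau W$, where $W$ is the least expected Hamming distance in a coupling of $\rho$ and $\rho'$. Therefore
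$$\tau W\le\tau W+\mathrm{KL}(\rho'\|m_\Lambda)=J(F)=\mathrm{KL}(\rho\|m_\Lambda)-\mathrm{KL}(\rho\|\rho')\le\mathrm{KL}(\rho\|m_\Lambda).$$
The expectation of the right side is $|\Lambda|\big(\mathsf P(\varphi)-\mathbb E\varphi(z)-h(z\mid y)+o(1)\big)$. Use optimal couplings and average. ∎

Lemma 4 follows with $\tau=\varepsilon-\varepsilon_0$, $\delta=\tau\alpha/3$, the function $\varphi$ from (a), and $V=\{\mu:\int\varphi\,d\mu>\int\varphi\,d\nu-\delta\}$. ∎

## 4. Approximate isomorphisms inside a tube

This section applies to both settings.

**Lemma 6.** *Every $\lambda\in\mathcal J$ is a limit of ergodic $\lambda_j\in\mathcal J$ with $h(\lambda_j)\to h(\lambda)$. If $\lambda_x\in T(g,\varepsilon)$, we can arrange that $(\lambda_j)_x\in T(g,\varepsilon)$.*

*Proof.* For the first claim, the ergodic decomposition lets us assume that $\lambda=\sum_{i=1}^r\theta_i\lambda^i$ with each $\lambda^i$ ergodic. Glue these to an ergodic process $w=(q,x^1,\dots,x^r)$.

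Independently, give each site a uniform label in $[0,1]$ and a colour with law $(\theta_i)$, all independent. Let $C_t$ be the colour of the site with least label in $t+[-j,j]^d$. The process $C$ is mixing, and $\mathbb P(C_t\ne C_0)\to0$ for each $t$ as $j\to\infty$. Hence $x_t=x_t^{C_t}$ defines ergodic joinings $\lambda_j\to\lambda$.

Upper semicontinuity gives
$$\limsup_j h(w\mid x)\le\sum_i\theta_ih(w\mid x^i)=h(w)-h(\lambda).$$
Since $h(x)\ge h(w)-h(w\mid x)$, we get $\liminf h(\lambda_j)\ge h(\lambda)$. The opposite bound is upper semicontinuity.

For the second claim, apply Lemma 4 to these approximations, with $y$ trivial and errors tending to $0$. Then choose ergodic components whose error is at most the mean. ∎

**Lemma 7.** *Let $(u,v)$ be an ergodic pair with $h(u)>0$. There are factors $v^j$ of $u$ such that $(u,v^j)\to(u,v)$ in law and $\liminf h(v^j)\ge h_0:=\min(h(u),h(v))$.*

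*Proof.* For each possible value $a$ of $u_\Lambda$, choose $F(a)$ independently from the law of $v_\Lambda$ given $u_\Lambda=a$. Averaged over $F$, the pair $(u_\Lambda,F(u_\Lambda))$ has the law of $(u_\Lambda,v_\Lambda)$.

Given $u_\Lambda=a$ and $F(a)=w$, the expected mass of $F^{-1}(w)$ is at most $\mathbb P(u_\Lambda=a)+\mathbb P(v_\Lambda=w)$. By Markov's inequality and the ergodic and Shannon–McMillan theorems, we can therefore fix $F$ so that the following hold with probability $1-o(1)$ as $\Lambda$ grows.

* The empirical statistics of $(u_\Lambda,F(u_\Lambda))$ are within $o(1)$ of the law of $(u,v)$.
* The fibre of $F$ containing $u_\Lambda$ has mass at most $e^{-|\Lambda|(h_0-o(1))}$.

In particular, $H(F(u_\Lambda))\ge|\Lambda|(h_0-o(1))$.

Take a Rokhlin tower for $u$ of shape $\Lambda$ and measure $1-o(1)$, with base $E$ independent of $u_\Lambda$. Define $v^j$ by writing $F(u_\Lambda)$ on the tower and a fixed letter elsewhere. The joint laws converge. The partition into the base, the rest of the tower and the remainder has entropy $o(1)$. Thus
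$$h(u\mid v^j)\le\mathbb P(E)\,H(u_\Lambda\mid F(u_\Lambda))+o(1)\le h(u)-h_0+o(1).\qquad∎$$

The next lemma writes a process of small entropy into a given process while barely changing its conditional probabilities. It is important that $\kappa$ does not depend on $\beta$.

**Lemma 8.** *Given $\varepsilon_0<\varepsilon$ and $\alpha>0$, there is $\kappa>0$ with the following property. Suppose that $y$ is ergodic, $h(y)<\kappa$ and $r_g(x\mid y)\le\varepsilon_0$. For every $\beta>0$, the pair $(x,y)$ can be joined with a process $x'$ such that $r_g(x')<\varepsilon$, $\mathbb P(x'_0\ne x_0)<\alpha$, and $y_0$ is $\beta$-decodable from $x'$.*

*Proof.* Let $s$ be any $\{0,1\}$-valued process that is conditionally independent of $x$ given $y$. Form $x'$ by overwriting each $x_t$ with $s_t$, independently with probability $\theta$.

Let $F\subset\Pi$ be the window of $g$, taken to be an interval $[-M,-1]$ in setting (I). Condition on $y$, $s$, $x_{\Pi\setminus F}$ and the overwriting decisions in $\Pi\setminus F$. For each $w\in A^F$, consider the event that $x'_F=w$ and nothing in $F\cup\{0\}$ is overwritten. Its probability is at least $c^{|F|}(1-\theta)^{|F|+1}$, where $c=c(g,\varepsilon_0)>0$. Given this event, the law of $x'_0$ is within $\varepsilon_0$ of $g(\cdot\mid w)$.

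The probability of any overwriting in $F\cup\{0\}$ is at most $(|F|+1)\theta$. Hence $r_g(x')\le\varepsilon_0+O(\theta)$, with a constant depending only on $g$ and $\varepsilon_0$. Fix $0<\theta<\alpha$ making this bound less than $\varepsilon$, and put $\kappa=\theta^2/100$.

We now choose $s$. Let $\Lambda$ be a large cube and $n=|\Lambda|$. Choose a list of at most $e^{\kappa n}$ names, consisting of a blank and of values of $y_\Lambda$ with total probability $1-o(1)$. For each name $u$, choose a codeword $s^u\in\{0,1\}^\Lambda$ independently and uniformly. Tile $\mathbb Z^d$ by translates of $\Lambda$, with an independent uniform offset. On each tile let $s$ be the codeword of its $y$-name, using the blank for unlisted names.

Put $\chi(0)=-1$, $\chi(1)=1$, and $\chi=0$ on other letters. Define
$$Z(t,u)=\sum_{j\in\Lambda}\chi(s^u_j)\,\chi(x'_{t+j}).$$
If $t+\Lambda$ is the tile containing $0$ and $u$ is its name, then $Z(t,u)>\theta n/2$ with probability $1-o(1)$.

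For any other pair $(t,u)$ with $0\in t+\Lambda$, condition on everything except the codewords. Each summand then has mean zero. At most $2n$ codeword bits occur in the sum, each in at most two summands. The bounded differences inequality gives
$$\mathbb P\big(Z(t,u)>\theta n/2\big)\le e^{-\theta^2n/64}.$$
There are at most $ne^{\kappa n}$ such pairs. So, with probability $1-o(1)$, these scores identify the tile containing $0$ and its $y$-name. For large $n$, some fixed choice of codewords has error less than $\beta$. ∎

**Lemma 9.** *Fix a splitting $(b,y)$ of $X$. Let $\lambda_j\in\mathcal J$ be ergodic with $h(\lambda_j)\ge h$, and suppose $y_0$ is decodable from $x$ with error tending to $0$. Then there are $\lambda'_j\in\mathcal J$ with the same $x$-marginals, at distance $o(1)$ from $\lambda_j$, under which $q_0$ is decodable with error tending to $0$.*

*Proof.* Lemma 7, with $u=x$, gives a factor $(\hat b,\hat y)$ of $x$ with entropy at least $h-o(1)$. We may take the law of $(\hat b,\hat y,x)$ as close as we like to that of $(b,y,x)$. In particular, the local decoder of $y_0$ also decodes $\hat y_0$ with error $o(1)$. Thus $\lambda_j(\hat y_0\ne y_0)\to0$.

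Let $\pi$ be the law of $b_0$, which we may assume has full support. Then
$$h(\hat b\mid y)\ge h-h(y)-o(1)=H(\pi)-o(1),$$
and the law of $\hat b_0$ tends to $\pi$. So the law $\rho$ of $\hat b_\Lambda$ given $y_\Lambda$ satisfies $\mathbb E\,\mathrm{KL}(\rho\|\pi^\Lambda)\le o(1)|\Lambda|$ as $j\to\infty$, uniformly in $\Lambda$.

Marton's inequality [13] couples $\rho$ and $\pi^\Lambda$ with expected Hamming distance at most $(|\Lambda|\,\mathrm{KL}(\rho\|\pi^\Lambda)/2)^{1/2}$. Averaging gives an i.i.d. process $b^*$ with marginal $\pi$, independent of $y$, such that $\mathbb P(b^*_0\ne\hat b_0)\to0$.

The pair $(b^*,y)$ is an exact copy of $X$, and it differs from the factor $(\hat b,\hat y)$ of $x$ at density $o(1)$. Let $\lambda'_j$ be its joining with $x$. Since $q_0$ is a fixed measurable function of the splitting, it is decodable with error $o(1)$. ∎

Call $(g,\varepsilon,U)$ **admissible** if $U\subset\mathcal J$ is open and convex and contains joinings $\lambda^-,\lambda^+$ with
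$$\lambda^\pm_x\in T(g,\varepsilon),\qquad h(\lambda^-)<h<h(\lambda^+).$$
We will also use this definition for kernels that are not local.

**Proposition 10.** *Let $(g,\varepsilon,U)$ be admissible and $0<\alpha\le1$. There are a measurable $\Phi$ and a local $\Psi$ such that $(g,\varepsilon,U')$ is admissible, where*
$$U'=\{\lambda\in U:\ \lambda(x_0\ne\Phi(q))<\alpha,\ \ \lambda(q_0\ne\Psi(x))<\alpha\}.$$

*Proof.* Let $\lambda$ be the convex combination of $\lambda^\pm$ with $h(\lambda)=h$. It suffices to find joinings $\lambda^*$, arbitrarily close to $\lambda$ in law and in entropy, with $\lambda^*_x\in T(g,\varepsilon)$ and with both error probabilities below $\alpha/2$ for suitable $\Phi,\Psi$. The joinings $(1-\frac\alpha2)\lambda^*+\frac\alpha2\lambda^\pm$ then show admissibility.

Choose $\varepsilon_0<\varepsilon$ with $\lambda^\pm_x\in T(g,\varepsilon_0)$. For small $\gamma>0$, put $\lambda^\gamma=(1-\gamma)\lambda+\gamma\lambda^+$ and $\omega=h(\lambda^\gamma)-h>0$. Choose $0<\zeta<\gamma$ so that $\bar d$-distance at most $6\zeta$ changes entropy by less than $\omega/2$. Take $\delta<\omega$ and $V$ from Lemma 4 for $(\lambda^\gamma_x,\varepsilon_0,\zeta)$. Take $\kappa$ from Lemma 8 for $(\varepsilon_0,\varepsilon,\zeta)$.

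By Lemmas 6 and 7, $\lambda$ is a limit, in law and in entropy, of joinings $\lambda^\Phi$ under which $x_0=\Phi(q)$. Apply Lemma 6 to $(1-\gamma)\lambda^\Phi+\gamma\lambda^+$. For suitable $\Phi$ we obtain an ergodic joining $(q,z)$, within distance $\gamma$ of $\lambda^\gamma$, such that
$$\operatorname{law}(z)\in V,\qquad h(z)>h(\lambda^\gamma)-\delta/2,\qquad\mathbb P(z_0\ne\Phi(q))<2\gamma.$$

Take a splitting $(b,y)$ of $X$ with $h(y)<\min(\kappa,\delta/2)$. Then $h(z\mid y)>h(\lambda^\gamma)-\delta$. Apply Lemma 4 and then Lemma 8. For each $\beta>0$ we get a joining $(q,z,x)$ with $r_g(x)<\varepsilon$ and $\mathbb P(x_0\ne z_0)<2\zeta$, in which $y_0$ is $\beta$-decodable from $x$.

By Markov's inequality, some ergodic component has these properties with errors $6\zeta$ and $3\beta$. On that component $h(x)>h$.

Let $\beta\to0$ and apply Lemma 9. We obtain $\lambda^*$ under which $q_0$ is $\gamma$-decodable and $\lambda^*(x_0\ne\Phi(q))<9\gamma$. As $\gamma\to0$, these joinings can be chosen to tend to $\lambda$. Their entropies exceed $h$, so they tend to $h$ by upper semicontinuity. ∎

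## 5. Narrowing a tube

**Proposition 11.** *Let $\varepsilon_1<\varepsilon$, let $\nu\in T(g,\varepsilon_1)$, and let $\mathcal W$ be a neighbourhood of $\nu$. There is a neighbourhood $V$ of $\nu$ with the following property. For all ergodic $\nu_1,\nu_2\in V\cap T(g,\varepsilon_1)$ and all $0<\alpha<1$, there are a local kernel $g'$ and $0<\varepsilon'<\varepsilon-\varepsilon_1$ such that $\Delta(g',g)+\varepsilon'<\varepsilon$ and*

*(a) $T(g',\varepsilon')\subset\mathcal W$;*

*(b) for $i=1,2$, the tube $T(g',\varepsilon')$ contains a law at $\bar d$-distance less than $\alpha$ from $\nu_i$.*

### Proof in setting (II)

Choose a finite nonempty $F$ and $\eta>0$ such that $\|\mu_F-\nu_F\|_1\le2\eta$ implies $\mu\in\mathcal W$. Let $V=\{\mu:\|\mu_F-\nu_F\|_1<\eta\}$. Put
$$\tau=\frac{\varepsilon-\varepsilon_1}2,\qquad\kappa=\frac\tau{2|F|},\qquad\varepsilon'=\min\Big(\tau,\frac{\kappa\eta}2\Big),\qquad\delta=\frac{\alpha\varepsilon'}4.$$
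Lemma 5(a), applied to $(\nu_1+\nu_2)/2$, gives $\varphi$ with $\Delta(g_\varphi,g)<\varepsilon_1$ and $\mathrm{def}_\varphi(\nu_i)<\delta$ for both $i$.

Let $e_\Lambda(x)$ be the empirical law of the patterns $x_{t+F}$, $t\in\Lambda$. Put
$$\chi=\big(\|e_\Lambda-\nu_F\|_1-\eta\big)_+.$$
By ergodicity, $\kappa\int\chi\,d\nu_i<\delta$ for large $\Lambda$. Set $\varphi'=\varphi-\kappa\chi$ and $g'=g_{\varphi'}$.

Changing one letter changes the sum of the translates of $\chi$ by at most $2|F|$. Hence $\Delta(g',g)<\varepsilon_1+\tau$. Also,
$$\mathsf P(\varphi)-2\delta\le\mathsf P(\varphi')\le\mathsf P(\varphi),\qquad\mathrm{def}_{\varphi'}(\nu_i)<2\delta.$$
Lemma 5(b), with radius $\varepsilon'/2$, now gives (b).

Let $\mu\in T(g',\varepsilon')$, and let $m_{\Lambda'}$ be the finite-volume law for $\varphi'$. The function $\log(\mu_{\Lambda'}/m_{\Lambda'})$ changes by at most $\varepsilon'$ when an interior letter changes, and by a bounded amount when a letter near the boundary changes. Its minimum is at most $0$. Letting $\Lambda'$ grow gives $\mathrm{def}_{\varphi'}(\mu)\le\varepsilon'$. Therefore
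$$\kappa\int\chi\,d\mu\le\mathrm{def}_{\varphi'}(\mu)+2\delta\le\kappa\eta.$$
Jensen's inequality gives $\|\mu_F-\nu_F\|_1\le2\eta$, proving (a). ∎

### Proof in setting (I)

**Step 1. The neighbourhood.** Take $M$ at least the memory of $g$, and let $p$ be the $M$-step conditional probabilities of $\nu$. Then $\Delta(p,g)<\varepsilon_1$. Define
$$D_t=\Big(1_{x_{t-M}\dots x_{t-1}=w}\,\big(1_{x_t=a}-p(a\mid w)\big)\Big)_{w\in A^M,\,a\in A},$$
$$B_t=1_{x_t=1}-p(1\mid x_{t-M}\dots x_{t-1}).$$
Write $D_I,B_I$ for their sums over $t\in I$, and use the $\ell^1$ norm. Then $\|D_t\|\le2$ and $|B_I|\le\|D_I\|$.

If $\int D_0\,d\mu=0$, then $\mu$ and $\nu$ agree on words of length $M+1$, because the Markov chain $p$ has a unique stationary law. By compactness we can choose $M$ and $\eta_0>0$ so that
$$\Big\|\int D_0\,d\mu\Big\|\le\eta_0\ \Longrightarrow\ \mu\in\mathcal W.$$

Choose $0<\varepsilon'<\varepsilon-\varepsilon_1$ so that vectors at $\Delta$-distance at most $\varepsilon'$ are at $\ell^1$-distance at most $\eta_0/2$.

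To *bias* a vector by a real number means to add that number to the probability of $1$ and subtract it from the probability of $0$. Choose $0<\theta<1$ so that biases of size at most $4\theta$ move every vector within $\varepsilon_1$ of a value of $g$ by at most $\varepsilon'/2$. Put
$$\eta=\frac{\min(\theta,\eta_0)}{10},\qquad V=\Big\{\mu:\Big\|\int D_0\,d\mu\Big\|<\eta/2\Big\}.$$

**Step 2. Block laws and messages.** Now let $\nu_1,\nu_2,\alpha$ be given. Fix an integer $R>16/\alpha$ and $0<\zeta<\alpha/8$ with $4(M+1)\zeta R<\eta/4$. Put $\kappa=\eta^2/(8R)$. We use the lengths
$$N=Rm,\qquad n=N+4m,$$
where $m$ is chosen last and is large.

For each $i$, take a splitting $(b,y)$ of $\nu_i$ with $h(y)<\kappa$. Approximate the original process by a local coding $z$ of $(b,y)$, of some radius $L$, with error below $\zeta$ and law in $V$. Given $y$, the law of $z_{[1,N]}$ depends only on $u=y_{[1-L,N+L]}$. Call this law $\rho_{i,u}$.

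By taking $h(y)$ and then the coding error small enough, we make the law of $z$ as close to $\nu_i$, and $h(z\mid y)$ as close to $h(\nu_i)$, as we wish. We can thus arrange that (3) holds for the laws $\rho_{i,u}$, with threshold $\varepsilon_0=\varepsilon_1$ and with $\zeta^2$ in place of $\alpha$. By (2), the repaired word has more than $\zeta N$ errors with probability at most $\zeta$. The bound (2) is uniform in the initial word.

For each $i$, list at most $e^{\kappa N}$ names $u$ with total probability $1-o(1)$. A *message* is a triple $(i,u,\ell)$, where $u$ is a listed name or a blank and $0\le\ell\le2m$. For large $m$ there are at most $e^{\eta^2m/4}$ messages.

Assign to the messages codewords $s\in\{-1,1\}^m$ with pairwise inner products at most $m/2$. A random choice works, since each pair fails with probability at most $e^{-m/8}$.

**Step 3. The new kernel.** Call a time $\tau$ a *marker* if $B_{(\tau-m,\tau]}>3\theta m$.

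To define $g'$ at time $t$, let $\tau$ be the latest marker in $[t-n,t-1]$. If there is none, or if $t\le\tau+2m$, call $t$ *inactive*. Otherwise decode the message $(i,u,\ell)$ whose codeword maximizes
$$\sum_{j=1}^ms_jB_{\tau+m+j},$$
breaking ties by a fixed rule. Put $t_0=\tau+2m+\ell$. Call $t$ *active* if $u$ is not blank, $t_0<t\le t_0+N$, and
$$\|D_I\|\le\eta m\quad\text{for every interval }I\subset(t_0,t)\text{ with }|I|\le m.\tag{4}$$
All other times are inactive.

At inactive times let $g'=p$. At an active time, consider the repaired word for $\rho_{i,u}$ with initial word $x_{t_0-M+1}\dots x_{t_0}$. Let $g'$ be the conditional law of its next letter, given that it begins with $x_{t_0+1}\dots x_{t-1}$. This defines a local kernel with $\Delta(g',g)\le\varepsilon_1$.

If $t$ is active, then all of $(t_0,t]$ is active and all of $(\tau,t_0]$ is inactive. So runs of active times are separated by at least $2m$ inactive times. Together with (4), this shows that for **every** sequence $x$ and every interval $I$ of length $m$, the active times in $I$ form a single, possibly empty, interval $I'$ with
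$$\|D_{I'}\|\le\eta m+2.\tag{5}$$

**Step 4. Proof of (a).** Let $\mu\in T(g',\varepsilon')$. By (5) and stationarity, active times contribute at most $\eta+2/m$ to $\|\int D_0\,d\mu\|$. At an inactive time, the conditional expectation of $D_0$ given the past has norm at most $\eta_0/2$. For large $m$ the total is at most $\eta_0$, so $\mu\in\mathcal W$.

**Step 5. A process that follows $z$.** Fix $i$ and the corresponding $(b,y,z)$. Starting from a fixed past, we construct a non-stationary sequence $x$ in cycles of length $n$. Number the times in a cycle $1,\dots,n$, and call $(4m,n]$ its *body*. Let $u$ be the $y$-name of the body extended by $L$ on both sides, or the blank if that name is unlisted.

1. At times $1,\dots,m$, draw from $g'$ biased by $4\theta$.
2. At a time $t\in(m,4m]$, let $\tau$ be the latest marker before $t$. If $1\le\tau<2m$ and $t=\tau+m+j$ with $1\le j\le m$, draw from $g'$ biased by $\theta s_j$, where $s$ is the codeword of $(i,u,2m-\tau)$. Otherwise draw from $g'$.
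3. If time $4m+1$ is active, with $t_0=4m$ and the correct pair $(i,u)$, repair the actual word $z_{(4m,n]}$. Output the repaired word for as long as this run of active times lasts. At all other times of the body, draw from $g'$.

All draws use fresh randomness. Let $\mathcal F_t=\sigma(y,x_{\le t})$.

For $4m>2L$, the words of $z$ in different bodies are independent given $y$. So in rule 3 the current word has law $\rho_{i,u}$ given $\mathcal F_{4m}$. By the definition of $g'$, the law of $x_t$ given $\mathcal F_{t-1}$ is therefore **always** $g'$ biased by some $\theta_t$. Here $\theta_t=4\theta$ at the first $m$ times of a cycle, and $|\theta_t|\le\theta$ at the other times. In particular, this law is always within $\varepsilon'/2$ of $g'$.

**Step 6. Synchronization.** Put $\xi_t=1_{x_t=1}-\mathbb P(x_t=1\mid\mathcal F_{t-1})$. At inactive times, $B_t=\xi_t+\theta_t$.

Call a cycle *good* if all the following sums have absolute value at most $\eta m$:

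* $\sum_{t\in I}\xi_t$, for each interval $I$ in the cycle of length at most $m$;
* $\sum_{j=1}^ms_j\xi_{t+j}$, for each codeword $s$ and each window $(t,t+m]$ in the cycle.

By Azuma's inequality, a cycle fails to be good with probability at most
$$2\big(n^2+ne^{\eta^2m/4}\big)e^{-\eta^2m/2}=o(1).$$

Consider a good cycle. An interval $I\subset(m,n]$ of length $m$ consists of at most one active and two inactive intervals. By (5),
$$B_I\le\theta m+3\eta m+2<3\theta m.$$
Thus there are no markers in $[2m,n]$.

If the cycle contains a marker, let $\tau$ be the last one. The times in $(\tau+m,\tau+2m]$ are inactive and carry the biases of rule 2. The intended codeword scores at least $(\theta-\eta)m$. Every other codeword scores at most $(\theta/2+\eta)m$, which is smaller. The message is therefore decoded correctly, and $t_0=4m$.

It follows that **after a good cycle, the first $m$ times of the next cycle are inactive**. Indeed, a marker from before the good cycle has expired. The last marker of the good cycle, if there is one, has $t_0+N=n$. A marker in the new cycle is too recent to make these times active.

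If the next cycle is also good, then in that cycle $B_{[1,m]}\ge(4\theta-\eta)m>3\theta m$, so it contains a marker. Hence, in the second of two consecutive good cycles, rule 3 starts to output the repaired word whenever $u$ is not blank.

**Step 7. Proof of (b).** The process $z$ is ergodic with law in $V$, and $N/m$ is fixed. By the ergodic theorem, with probability $1-o(1)$ we have $\|D_I(z)\|\le2\eta m/3$ for all intervals $I$ of length at most $m$ in a given body.

If the repaired word also has at most $\zeta N$ errors, its corresponding sums have norm at most
$$2\eta m/3+4(M+1)\zeta N+4M<\eta m.$$
In that case (4) never interrupts the output. In a good cycle no marker interrupts it either.

So in each cycle after the first, with probability at least $1-\zeta-o(1)$, the sequences $x$ and $z$ differ in at most $\zeta N$ places of the body. Averaging gives a stationary joining with
$$r_{g'}(x)\le\varepsilon'/2,\qquad\mathbb P(x_0\ne z_0)\le4/R+2\zeta+o(1).$$
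The law of $z$ is within $\bar d$-distance $\zeta$ of $\nu_i$. For large $m$ this proves (b). ∎

## 6. Proof of Theorem 1

Let $p$ be a positive vector with $H(p)=h$. It is not uniform, so there are vectors arbitrarily close to it with larger and with smaller entropy. Their i.i.d. processes, joined independently with $X$, show that $(g_1,\varepsilon_1,U_1)=(p,\varepsilon_1,\mathcal J)$ is admissible for every $\varepsilon_1>0$.

We construct admissible triples $(g_n,\varepsilon_n,U_n)$ with the following properties.

1. $U_{n+1}\subset U_n$. There are a measurable $\Phi_n$ and a local $\Psi_n$ such that every $\lambda\in U_{n+1}$ satisfies $\lambda(x_0\ne\Phi_n(q))<1/n$ and $\lambda(q_0\ne\Psi_n(x))<1/n$.
2. $\Delta(g_{n+1},g_n)+\varepsilon_{n+1}<\varepsilon_n$ and $\varepsilon_{n+1}<1/n$.
3. $T(g_{n+1},\varepsilon_{n+1})$ has diameter at most $1/n$ in the weak metric.

Suppose the $n$th triple is given. Approximate $g_n$ by a local kernel $g$, and choose $\varepsilon$ so that $\Delta(g,g_n)+\varepsilon<\varepsilon_n$ and $(g,\varepsilon,U_n)$ is admissible. Proposition 10 gives $U_{n+1}$ satisfying property 1, together with witnesses $\lambda^\pm\in U_{n+1}$.

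Choose $\tilde\varepsilon\in(\varepsilon-1/n,\varepsilon)$ with $\lambda^\pm_x\in T(g,\tilde\varepsilon)$. Let $\lambda$ be the convex combination of $\lambda^\pm$ with entropy $h$. Apply Proposition 11 to $\tilde\varepsilon<\varepsilon$, to $\nu=\lambda_x$, and to a neighbourhood $\mathcal W$ of diameter at most $1/n$. It gives a neighbourhood $V$.

Take points of the segment $[\lambda^-,\lambda^+]$ close to $\lambda$ on either side, and apply Lemma 6 to them. We get two ergodic joinings in $U_{n+1}$ whose $x$-laws lie in $V\cap T(g,\tilde\varepsilon)$ and have entropies on opposite sides of $h$.

For these two laws and a small $\alpha$, Proposition 11 gives $(g_{n+1},\varepsilon_{n+1})$ with properties 2 and 3. Glue our two joinings to the $\bar d$-joinings from part (b). If $\alpha$ is small enough, the resulting joinings remain in $U_{n+1}$ and their entropies remain on opposite sides of $h$. This completes the induction.

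By property 2, the kernels converge uniformly to a kernel $g$ with $\Delta(g,g_n)<\varepsilon_n$ for all $n$. In particular, $\Delta(g,p)<\varepsilon_1$.

Choose $\lambda_n\in U_n$ with $x$-law in $T(g_n,\varepsilon_n)$. Let $\lambda$ be a limit point, and put $\mu=\lambda_x$. Since $r_g((\lambda_n)_x)<2\varepsilon_n\to0$, inequality (1) shows that $\mu$ is consistent with $g$. Every invariant measure consistent with $g$ lies in every $T(g_n,\varepsilon_n)$. By property 3, $\mu$ is the only one.

Finally, property 1 gives, for every $n$,
$$\lambda(x_0\ne\Phi_n(q))\le1/n,\qquad\lambda(q_0\ne\Psi_n(x))\le1/n.$$
Thus, under $\lambda$, each of the processes $q$ and $x$ is a measurable function of the other. The joining $\lambda$ is the graph of an isomorphism between $X$ and $(A^{\mathbb Z^d},\mu)$. ∎

## 7. Proof of Theorem 3

We work in setting (I) and use the correspondence between $g$-functions and circle maps, as in [14]. Put $\xi(x)=\sum_{j\ge1}x_{-j}k^{-j}$. Call $g$ a *circle kernel* if $g(a\mid x)=\gamma_a(\xi(x))$, where each $\gamma_a$ is continuous on $[0,1]$ and $\gamma_a(0)=\gamma_a(1)=1/k$. The circle kernels form a closed set of kernels.

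**Obtaining a circle kernel.** We run the induction of §6 with circle kernels. We keep only properties 1 and 2, since property 3 was used only for uniqueness. Start with $g_1\equiv1/k$ and with $\varepsilon_1$ large enough for admissibility.

Suppose $g_n$ is a circle kernel. The inductive step gives an admissible triple $(g',\varepsilon',U')$, where $g'$ has some finite memory $M\ge1$. Let $\chi:[0,1]\to[0,1]$ be continuous, equal to $1$ near the points $jk^{-M}$, and zero at distance at least $k^{-M-\ell}$ from them. Put
$$g''=(1-\chi\circ\xi)\,g'+(\chi\circ\xi)\,g_n.$$
This is a circle kernel. By convexity, $\Delta(g'',g_n)\le\Delta(g',g_n)$.

We claim that $(g'',\varepsilon',U')$ is admissible for large $\ell$. Let $z$ be the $A$-valued process in one of the two witnessing joinings, and put $x_t=z_t$ for $t\le0$. For $t\ge1$, put $x_t=z_t$ if the preceding $M$ letters agree and $\chi\circ\xi$ vanishes at the current past of $x$. Otherwise draw $x_t$ from $g''$ with fresh randomness.

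The law of $x_t$ given both pasts is within $r_{g'}(z)<\varepsilon'$ of $g''$. Its entries are bounded below by some $c>0$ independent of $\ell$.

For $\chi\circ\xi$ to be nonzero, $\ell$ specified consecutive letters must all equal $0$ or all equal $k-1$. This has probability at most $2(1-c)^\ell$. As in (2), each such occurrence causes at most $Mc^{-M}$ errors in expectation. Averaging gives a law in $T(g'',\varepsilon')$ whose $\bar d$-distance from $z$ is at most $2Mc^{-M}(1-c)^\ell$. For large $\ell$ this proves the claim, and we take $g_{n+1}=g''$.

The limit argument of §6 now represents $X$ by a measure $\mu$ consistent with a circle kernel $(\gamma_a)$.

**The circle map.** The law $\hat\mu$ of $\xi(x)$ is nonatomic and has full support. So $G(s)=\hat\mu[0,s]$ is a homeomorphism of $[0,1]$ carrying $\hat\mu$ to Lebesgue measure. Define a circle map by
$$f(G(s))=G(ks\bmod1).$$

The shift $\sigma$ satisfies $\xi(\sigma x)=(x_0+\xi(x))/k$. Consistency and stationarity give $\hat\mu((a+E)/k)=\int_E\gamma_a\,d\hat\mu$ for Borel sets $E\subset[0,1]$. The inverse branches $v_a$ of $f$ therefore satisfy
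$$v_a(t)=v_a(0)+\int_0^t\gamma_a(G^{-1}(s))\,ds.$$
Their derivatives are continuous, lie in $(0,1)$, sum to $1$, and equal $1/k$ at the endpoints. Hence $f$ is a $C^1$ expanding circle map of degree $k$ that preserves Lebesgue measure.

The map $x\mapsto G(\xi(x))$ intertwines $\sigma^{-1}$ with $f$, and almost surely determines the past of $x$. So the natural extension of $f$ is the inverse of $X$. Applying the construction to the inverse of the given transformation proves the theorem. ∎

## References

1. T. Austin, *Measure concentration and the weak Pinsker property*, Publ. Math. IHÉS 128 (2018); arXiv:1705.00302.
2. S. Barbieri, R. Gómez, B. Marcus, T. Meyerovitch, S. Taati, *Gibbsian representations of continuous specifications: the theorems of Kozlov and Sullivan revisited*, arXiv:2001.03880.
3. N. Berger, D. Conache, A. Johansson, A. Öberg, *Doeblin measures: uniqueness and mixing properties*, arXiv:2303.13891.
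4. M. Bramson, S. Kalikow, *Nonuniqueness in g-functions*, Israel J. Math. 84 (1993).
5. R. Burton, M. Keane, J. Serafin, *Residuality of dynamical morphisms*, Colloq. Math. 84/85 (2000).
6. N. Bushaw, K. Gunderson, S. Kalikow, *Random-step Markov processes*, arXiv:1410.1457.
7. C. Hoffman, *A Markov random field which is K but not Bernoulli*, Israel J. Math. 112 (1999).
8. R. Israel, *Convexity in the Theory of Lattice Gases*, Princeton University Press, 1979.
9. A. Johansson, A. Öberg, M. Pollicott, *Unique Bernoulli g-measures*, J. Eur. Math. Soc. 14 (2012).
10. S. Kalikow, *Random Markov processes and uniform martingales*, Israel J. Math. 71 (1990).
11. S. Kalikow, *Infinite partitions and Rokhlin towers*, Ergodic Theory Dynam. Systems 32 (2012); arXiv:1108.5721.
12. S. Kalikow, Y. Katznelson, B. Weiss, *Finitarily deterministic generators for zero entropy systems*, Israel J. Math. 79 (1992).
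13. K. Marton, *A simple proof of the blowing-up lemma*, IEEE Trans. Inform. Theory 32 (1986).
14. A. Quas, *Non-ergodicity for $C^1$ expanding maps and g-measures*, Ergodic Theory Dynam. Systems 16 (1996).
15. A. Quas, *A $C^1$ expanding map of the circle which is not weak-mixing*, Israel J. Math. 93 (1996).
16. A. Rosenthal, *Finite uniform generators for ergodic, finite entropy, free actions of amenable groups*, Probab. Theory Related Fields 77 (1988).
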